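# P-minimal flows on arithmetic homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Peterzil and Starchenko described the closure of the image of an o-minimal set in a nilmanifold. We solve the corresponding problem over $\mathbb Q_p$, for all $S$-arithmetic homogeneous spaces. The orbit closure of a subanalytic subset of a unipotent group consists of finitely many definable families of homogeneous sets, and these families depend on neither the lattice nor the base point.

The proof rests on a description of all limit distributions of sequences of maps definable in a P-minimal structure. As a second application, we obtain a $p$-adic version of Shah's theorem on expanding translates. It shows that the $p$-adic Dirichlet theorem cannot be improved at almost any point of a nondegenerate manifold.

## 1. Introduction

The way a tame subset of a group winds around a finite volume quotient has been studied for real polynomial, analytic and o-minimal sets. This paper treats $p$-adic definable sets. The real arguments rely on monotonicity and Taylor expansions. We replace these tools by counting arguments for definable families of $\mathbb Z_p$-lattices, which work in every P-minimal structure.

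We first review the known results, then fix the setting, and finally state our theorems.

### 1.1. Algebraic and o-minimal flows

Ullmo and Yafaev [UY] raised the problem of describing the closure of the image of an algebraic set in an abelian variety. Peterzil and Starchenko solved it for o-minimal sets in tori [PS1], and then in nilmanifolds.

**Theorem 1.1** ([PS2]). *Let $Y$ be a subset of a real unipotent group $U$, definable in an o-minimal structure. There are finitely many algebraic subgroups $H_i$ and closed definable sets $C_i$ such that, for every lattice $\Gamma\subseteq U$, the closure of $Y\Gamma/\Gamma$ is $\bigcup_i C_i\,\overline{H_i\Gamma/\Gamma}$.*

In general real homogeneous spaces, Shah treated polynomial maps [Sh1], and Bersudsky, Shah and Xing treated non-contracting polynomially bounded o-minimal curves [BSX]. Shah [Sh2] also proved that expanding translates of nondegenerate analytic curves equidistribute. He deduced that Dirichlet's theorem cannot be improved almost everywhere on such curves, a problem going back to Davenport and Schmidt [DS].

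Over $\mathbb Q_p$, limit distributions are understood for unipotent orbits [Ra, MT, To] and for polynomial maps [Gu]. They are also understood for translates of pieces of reductive orbits, under a stability hypothesis [RZ]. For $S$-adic forms of Dirichlet's theorem on manifolds, nondivergence estimates rule out improvements by sufficiently small constants [DG]. We know of no earlier $p$-adic version of Theorem 1.1, even for semi-algebraic sets, or of the theorem of [Sh2].

### 1.2. Tame sequences and their limits

Fix a P-minimal expansion of the field $\mathbb Q_p$ [HM]. This means that, in every elementarily equivalent structure, the definable subsets of the line are semi-algebraic. The value group $\mathbb Z$ is included as a sort, and definitions may use parameters. The semi-algebraic and subanalytic structures are P-minimal [DHM] and have definable Skolem functions [vdD, DvdD].

A *cube of level $j$* is a coset of $p^j\mathbb Z_p^d$, called a *ball* when $d=1$. Its *children* are its subcubes of level $j+1$. Haar measure is normalized by $\operatorname{vol}\mathbb Z_p^d=1$.

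Let $S$ be a finite set of places of $\mathbb Q$ containing $\infty$ and $p$. Let $G\subseteq \mathrm{SL}_n$ be a connected $\mathbb Q$-group without nontrivial $\mathbb Q$-characters, and let $\Gamma$ have finite index in $G(\mathbb Z_S)$. For a $\mathbb Q$-subgroup $M$, write $M_S=\prod_{v\in S}M(\mathbb Q_v)$ and $\Gamma_M=\Gamma\cap M_S$. We work in $X=G_S/\Gamma$. The *content* of a vector $w$ over $\prod_{v\in S}\mathbb Q_v$ is $\operatorname{cont}(w)=\prod_v\|w_v\|_v$.

**Definition 1.2.** A sequence of sets or maps is *uniformly definable* if its terms belong to one definable family. A sequence $\varphi_k\colon\mathbb Z_p^d\to G_S$ is *tame* if its $p$-components $\varphi_{k,p}$ are uniformly definable and its other components are constant maps, depending arbitrarily on $k$.

Fix a nonprincipal ultrafilter on $\mathbb N$. "For most $k$" refers to it, as do limits and boundedness in $k$ unless we say otherwise. The images of Haar measure under $t\mapsto(t,\varphi_k(t)\Gamma)$ have a weak-$*$ limit

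$$\nu=\int\delta_t\otimes\mu_t\,dt ,$$

where each $\mu_t$ is a measure on $X$ of mass at most $1$. Every limit point of these images arises from some ultrafilter.

For an algebraic group $M$, let $M^+$ be the subgroup generated by the unipotent elements of $M(\mathbb Q_p)$.

**Definition 1.3.** A $\mathbb Q$-subgroup $M\subseteq G$ is *of class $\mathcal F_p$* if no proper $\mathbb Q$-subgroup of $M$ contains $M^+$. In that case, $M^\natural$ denotes the closure of the group $M^+\Gamma_M$, and $\mathrm m_M$ denotes the $M^\natural$-invariant probability measure on $M^\natural\Gamma/\Gamma$.

A $\mathbb Q$-subgroup $M$ *confines* $(\varphi_k)$ on a cube $B$ if there are $\gamma_k\in\Gamma$ and a compact set $C$ with $\varphi_k(B)\gamma_k\subseteq CM_S$ for most $k$.

### 1.3. Overview of main results

The first theorem needs no smoothness, no Skolem functions and no condition on base points.

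**Theorem A.** *Let $(\varphi_k)$ be tame. Almost every $t$ lies in a cube $B$ such that one of the following holds.*

1. *$\mu_t=0$, and there are nonzero $w_k\in\bigwedge^i\mathbb Z_S^n$, for some $i$, with $\sup_B\operatorname{cont}(\varphi_kw_k)\to0$.*
2. *$\mu_t=b\,\mathrm m_M$ for some $b\in G_S$ and some subgroup $M$ of class $\mathcal F_p$ which confines $(\varphi_k)$ on $B$.*

The second solves the closure problem. We identify unipotent $\mathbb Q_p$-groups with their groups of $\mathbb Q_p$-points.

**Theorem B.** *Assume that the structure has definable Skolem functions. Let $Y$ be a definable subset of a unipotent $\mathbb Q_p$-group $U$. There are algebraic subgroups $H_1,\dots,H_r\subseteq U$ and closed definable sets $C_1,\dots,C_r\subseteq U$ with the following property. For all $G,S,\Gamma$, every algebraic embedding $U\subseteq G(\mathbb Q_p)$ and every $x\in X$,*

$$\overline{Yx}=\bigcup_{i=1}^r C_i\,\overline{H_ix}.$$

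Each $\overline{H_ix}$ is homogeneous by Ratner's theorem. We do not know whether the hypothesis on Skolem functions can be removed.

For the third theorem, consider the following elements of $\mathrm{SL}_{e+1}(\mathbb Q_p)$:

$$a_k=\operatorname{diag}(p^{-ek},p^k,\dots,p^k),\qquad u(\xi)=\begin{pmatrix}1&\xi\\0&I_e\end{pmatrix}.$$

Call $f\colon\mathbb Z_p^d\to\mathbb Q_p^e$ *nondegenerate* if the preimage of every affine hyperplane is null. This includes maps given by restricted power series with $1,f_1,\dots,f_e$ linearly independent, which are subanalytic.

**Theorem C.** *Let $f$ be definable and nondegenerate, let $\iota\colon \mathrm{SL}_{e+1}\to G$ be a $\mathbb Q_p$-homomorphism, and let $x\in X$. On any cube, the images of normalized Haar measure under $t\mapsto\iota(a_ku(f(t)))x$ converge, in the ordinary sense, to a homogeneous probability measure with support $\overline{\iota(\mathrm{SL}_{e+1}(\mathbb Q_p))x}$.*

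For $\xi\in\mathbb Z_p^e$, consider the system

$$|q_0+q_1\xi_1+\dots+q_e\xi_e|_p\le p^{-k},\qquad 0<\max_i|q_i|\le c\,p^{k/(e+1)}.\tag{1.1}$$

For $c=1$ it always has an integer solution, by Minkowski's theorem. This is the $p$-adic Dirichlet theorem. Its constant is optimal on manifolds, and the deduction is short enough to give here.

**Corollary D.** *Let $f\colon\mathbb Z_p^d\to\mathbb Z_p^e$ be definable and nondegenerate, let $c<1$, and let $I\subseteq\mathbb N$ be infinite. For almost every $t$, the system (1.1) with $\xi=f(t)$ has no integer solution for infinitely many $k\in I$.*

*Proof.* Let $\Lambda_k(\xi)$ be the lattice of integer solutions of the first inequality, rescaled to covolume $1$. Take $G=\mathrm{SL}_{e+1}$, $S=\{\infty,p\}$ and $\Gamma=G(\mathbb Z[1/p])$. For $0\le i\le e$, send $g\Gamma$ to the rescaling to covolume $1$ of

$$\{g_\infty q: q\in\mathbb Z[1/p]^{e+1},\ g_pq\in p^i\mathbb Z_p\times\mathbb Z_p^e\}.$$

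This map is continuous and $G(\mathbb R)$-equivariant, and it sends $a_ju(\xi)\Gamma$ to $\Lambda_{(e+1)j+i}(\xi)$. Since $G(\mathbb Q_p)\Gamma$ is dense in $G_S$, Theorem C shows that $\Lambda_k(f(t))$ equidistributes in the space of unimodular lattices, for $t$ in any cube.

The lattices with no nonzero vector in $[-c,c]^{e+1}$ form a nonempty open set, of measure $\delta>0$ say. Hence, for each $k_0$, the set of $t$ for which (1.1) is solvable for all $k\in I$ with $k\ge k_0$ has density at most $1-\delta$ in every cube. Such a set is null. ∎

Section 2 collects the results we quote. Section 3 contains the new estimates for definable families, which play the role of the growth estimates in [BSX]. Theorems A, C and B are proved in Sections 4, 5 and 6, respectively.

## 2. Preliminaries on definable sets and arithmetic quotients

### 2.1. Definable sets

Let $\Sigma\subseteq\mathbb Q_p$ be finite and nonempty, and let $m\ge1$. The *$(\Sigma,m)$-class* of $x$ is

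$$\{x':|x'-x|\le p^{-m}\operatorname{dist}(x,\Sigma)\}.$$

These classes partition $\mathbb Q_p$. Each has the form $\sigma+\lambda(1+p^m\mathbb Z_p)$ with $\sigma\in\Sigma$ and $\lambda\in\mathbb Q_p$.

**Theorem 2.1.** *Let $Y_{s,\kappa}\subseteq\mathbb Q_p$ be a definable family, with $\kappa\in\mathbb Z^r$. There are $l,m$ such that, for each $s$, there is a set $\Sigma_s$ of at most $l$ points for which every $Y_{s,\kappa}$ is a union of $(\Sigma_s,m)$-classes.*

*Proof.* In any P-minimal field, a definable set in one field variable $x$ and several value group variables $\kappa$ is definable in the pure valued field. This is [CD, Theorem C], which builds on [DH, Theorem 4.1]. By quantifier elimination, membership depends only on $\kappa$ and on the valuations and power residues of finitely many polynomials in $x$. Denef's cell decomposition [De] for these polynomials supplies $\Sigma_s$ and $m$. This applies to every $s$ in every elementary extension, so compactness bounds $l$ and $m$. ∎

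The essential point is that $\Sigma_s$ does not depend on $\kappa$. Chambille, Cubides Kovacsics and Leenknegt [CCL, Section 3] used this independence to prove a finiteness theorem for families of balls indexed by the value group. Lemma 3.7 below is a version of their theorem for lattices.

We use two further facts. The members of a definable family of subsets of $\mathbb Z$ are unions of boundedly many arithmetic progressions, finite or infinite, with bounded differences [CL, Proposition 2.4]. Semi-algebraic relations have semi-algebraic sections [vdD].

### 2.2. Arithmetic quotients

A group $M$ of class $\mathcal F_p$ is connected, its radical is unipotent, and it has no nontrivial $\mathbb Q$-characters. Thus $\Gamma_M$ is a lattice in $M_S$, and hence in $M^\natural$. The normal subgroup $M^+$ is closed, and $M(\mathbb Q_p)/M^+$ is compact. Moreover $M^+$ is semi-algebraic: modulo the radical, it is the image of the simply connected cover of the isotropic factors. See [Ma, Chapter I] for these facts.

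Call a connected $\mathbb Q$-subgroup $M$ *embedded* if $M_S/\Gamma_M\to X$ is proper. We then identify $M_S/\Gamma_M$ with its image. Let $M$ be embedded and let $v$ be a rational vector in a $\mathbb Q$-representation $V$ of $M$. Then $\Gamma_Mv$ is discrete in $V_S$, so the identity component of the stabilizer of $v$ is embedded. By Chevalley's theorem, a connected $\mathbb Q$-subgroup without nontrivial $\mathbb Q$-characters is the stabilizer of a rational vector, and so it is embedded. For the same reason, $X\to\mathrm{SL}_n(\mathbb Q_S)/\mathrm{SL}_n(\mathbb Z_S)$ is proper.

**Theorem 2.2** (Ratner, Margulis–Tomanov, Tomanov [Ra, MT, To]). *Let $W\subseteq G(\mathbb Q_p)$ be generated by one-parameter unipotent subgroups, and let $\mu$ be a $W$-invariant ergodic probability measure on $X$. There are a $\mathbb Q$-subgroup $P$, a finite index subgroup $P'\subseteq P_S$ and $g\in G_S$ such that $g^{-1}Wg\subseteq P'$ and $\mu$ is the $gP'g^{-1}$-invariant probability measure on $gP'\Gamma/\Gamma$.*

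A function $F\ge0$ is *$(C,\alpha)$-good* on a cube $B$ if, for all cubes $D\subseteq B$ and $0<\varepsilon\le1$,

$$\operatorname{vol}\{t\in D:F(t)<\varepsilon\sup\nolimits_DF\}\le C\varepsilon^\alpha\operatorname{vol}D.$$

**Theorem 2.3** (Kleinbock–Tomanov [KT]). *Given $C,\alpha,\rho,\varepsilon>0$ and $d$, there is a compact set $\mathcal C\subseteq X$ with the following property. Let $\varphi\colon B\to G_S$ be continuous on a cube $B\subseteq\mathbb Z_p^d$. Suppose that for every $i$ and every nonzero decomposable $w\in\bigwedge^i\mathbb Z_S^n$, the function $\operatorname{cont}(\varphi w)$ is $(C,\alpha)$-good on $B$ with supremum at least $\rho$. Then $\varphi(t)\Gamma\in\mathcal C$ outside a set of volume at most $\varepsilon$.*

This is their nondivergence theorem combined with Mahler's criterion. Note also that $\operatorname{cont}(w)\ge1$ for every nonzero $w\in\bigwedge^i\mathbb Z_S^n$, by the product formula.

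**Lemma 2.4.** *Let $N$ be a normal subgroup of class $\mathcal F_p$ in a $\mathbb Q$-group $M\subseteq G$, and put $J=N^\natural\Gamma_M$. Then $J$ is a closed subgroup and $N^+$ acts trivially on $M_S/J$. A finite $N^+$-invariant measure on $M_S/\Gamma_M$ is determined by its image in $M_S/J$.*

*Proof.* The group $\Gamma_M$ normalizes $N^\natural$ and has discrete image in $(M/N)_S$, so $J$ is a closed subgroup. The action is trivial because $N^+$ is normal in $M_S$.

Lift the measure to a right $\Gamma_M$-invariant Radon measure on $M_S$. Since $N^+$ is closed, normal and unimodular, left invariance under $N^+$ implies right invariance. The lift is therefore right invariant under $N^\natural$. So the conditional measures on the fibers $gN^\natural\Gamma_M/\Gamma_M$ are the translates $g\,\mathrm m_N$. ∎

## 3. Auxiliary results on definable families of lattices

This section does not assume Skolem functions. Here "lattice" means a $\mathbb Z_p$-lattice in $\mathbb Q_p^e$. The *distance* between $\Lambda$ and $\Lambda'$ is the least $a\ge 0$ with $p^a\Lambda\subseteq\Lambda'$ and $p^a\Lambda'\subseteq\Lambda$.

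### 3.1. Cubes cut by a definable set

A set *cuts* a cube if it meets the cube without containing it.

**Lemma 3.1.** *Let $Y_{s,\kappa}\subseteq\mathbb Q_p^d$ be a definable family, with $\kappa\in\mathbb Z^r$. There is $c$ such that, for all $s$ and $i\le j$, a cube of level $i$ contains at most $cp^{(j-i)(d-1)}$ cubes of level $j$ that are cut by some $Y_{s,\kappa}$.*

*Proof.* For $d=1$, apply Theorem 2.1. A ball of level $j$ at distance at least $p^{m-j}$ from $\Sigma_s$ lies in one class. So at most $lp^m$ balls of level $j$ are cut.

Let $d>1$, and suppose that $Y=Y_{s,\kappa}$ cuts a cube $D\times I$, where $I$ is a ball. Put

$$Y^{\exists}_I=\{x:(\{x\}\times I)\cap Y\ne\emptyset\},\qquad Y_I^\forall=\{x:\{x\}\times I\subseteq Y\}.$$

Either one of these sets cuts $D$, or $Y$ cuts $\{x\}\times I$ for every $x\in D$. Count cubes of the first kind by induction, for each of the $p^{j-i}$ balls $I$. Count those of the second kind by choosing one point in each of the $p^{(j-i)(d-1)}$ cubes $D$ and using the case $d=1$. ∎

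**Lemma 3.2.** *Let $r_k\colon\mathbb Z_p^d\to\mathbb Z$ and $f_k\colon\mathbb Z_p^d\to\mathbb Q_p^e$ be uniformly definable. Suppose that $(f_k)$ is uniformly bounded, with pointwise limit $f$.*

1. *Almost every $t$ lies in a cube on which $r_k$ is constant for most $k$.*
2. *For almost every $t$ and every $\varepsilon>0$, there is a cube containing $t$ on which $\|f_k-f(t)\|\le\varepsilon$ for most $k$. We call such $t$ regular; $f$ is continuous at regular points.*
3. *Definable sets have null boundary, and definable maps are continuous almost everywhere.*

*Proof.* Apply Lemma 3.1 to the sets $\{r_k=\kappa\}$. The cubes of level $j$ on which $r_k$ is nonconstant for most $k$ have total volume at most $cp^{-j}$. This proves (1). Applying (1) to $f_k$ modulo each power of $p$ gives (2). The first part of (3) is immediate from Lemma 3.1. The second follows by considering the preimages of the countably many cubes. ∎

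Part (2) has a consequence that we use repeatedly. If $(b_k)$ is tame and uniformly bounded, with limit $b$, then the limit measures of $(b_k\varphi_k)$ are $b(t)\mu_t$.

### 3.2. A doubling theorem

A sequence of subsets $P_k$ of a group has *at most $r$ clusters* if there are a compact set $C$ and elements $b_{k,1},\dots,b_{k,r}$ with $P_k\subseteq\bigcup_ib_{k,i}C$ for most $k$.

**Lemma 3.3.** *Fix a definable family of subsets of the upper triangular subgroup of $\mathrm{GL}_e(\mathbb Q_p)$. There is $c$ such that any sequence from this family with finitely many clusters has at most $c$ clusters.*

*Proof.* We prove this for all split solvable groups, by induction on dimension.

For the additive group, a set covered by boundedly many bounded balls contains no large ball. By Theorem 2.1, it therefore lies within bounded distance of $\Sigma_s$. For the multiplicative group, the valuations of elements of $P_k$ form a set of bounded cardinality. This set is a union of at most $c$ progressions with bounded differences, and each progression is one cluster.

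In general, choose a homomorphism $\chi$ onto one of these two groups, with a homomorphic section $\sigma$. Cover $\chi(P_k)$ by sets $a_{k,i}C$, whose number depends only on the family. We may take $C=\{|a|\le p^T\}$ or $C=\{|\operatorname{ord}a|\le T\}$, for some $T$. The sets

$$P'_{k,i}=\{\sigma(a_{k,i})^{-1}\,b\,\sigma(a_{k,i}^{-1}\chi(b))^{-1}: b\in P_k,\ \chi(b)\in a_{k,i}C\}$$

lie in $\ker\chi$ and have finitely many clusters there. They belong to one definable family, with $T$ as a parameter. Since $P_k\subseteq\bigcup_i\sigma(a_{k,i})P'_{k,i}\sigma(C)$, induction applies. ∎

The next lemma says that a definable family of lattices cannot jump in many balls of the same size.

**Lemma 3.4.** *Let $\Lambda(s,x)$, $x\in\mathbb Q_p$, be a definable family of lattices. Suppose that $\Lambda(s,\cdot)$ is constant on balls of level $j(s)+1$, where $j$ is definable. There are $A,c$ such that, for each $s$, at most $c$ balls of level $j(s)$ contain two points whose lattices are at distance greater than $A$.*

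*Proof.* Otherwise choose $s_k$ for which more than $k$ balls of level $j_k=j(s_k)$ contain two points whose lattices are at distance greater than $k$. The unions of these balls are uniformly definable. Fix $N$. By Lemma 3.1, such a union cuts boundedly many balls of level $j_k-N$. So for large $k$ it contains a ball $D_k$ of that level.

Enumerate the lattices attached to the subballs of $D_k$ of level $j_k+1$ as $\Lambda_{k,i}$, for $1\le i\le p^{N+1}$. Call $i,i'$ equivalent if the distance between $\Lambda_{k,i}$ and $\Lambda_{k,i'}$ is bounded in $k$. Apply Lemma 3.3 to the sets of triangular matrices $b$ for which $b\mathbb Z_p^e$ is one of the $\Lambda_{k,i}$. It shows that there are at most $c_1$ equivalence classes, with $c_1$ independent of $N$.

For a large constant $T$ and most $k$, each class corresponds to the set of $x\in D_k$ such that $\Lambda(s_k,x)$ is within distance $T$ of a given $\Lambda_{k,i}$. These sets belong to a family independent of $N$ and $T$. Each therefore cuts at most $c_2$ balls of level $j_k$, with $c_2$ independent of $N$. But every one of the $p^N$ balls of level $j_k$ in $D_k$ is cut by one of them. Thus $p^N\le c_1c_2$ for all $N$, a contradiction. ∎

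Let $y(s,x)\subseteq\mathbb Q_p^e$, $x\in\mathbb Q_p^d$, be a definable family of sets. With $s$ understood, let $\mathcal M(D)$ be the $\mathbb Z_p$-span of $\bigcup_{x\in D}y(s,x)$. Call a cube $D$ *$A$-exceptional* if $\mathcal M(D)$ is bounded and $p^A\mathcal M(D)\not\subseteq\mathcal M(D')$ for some child $D'$. This is a definable condition, because a bounded span is generated by at most $e$ of the spanning vectors.

**Lemma 3.5.** *There are $A,c\ge1$ such that, for all $s$ and $i\le j$, a cube of level $i$ contains at most $cp^{(j-i)(d-1)}$ $A$-exceptional cubes of level $j$.*

*Proof.* Introduce an integer parameter $\rho$. To each cube $D'$ of level $j+1$, attach the lattice $\mathcal M(D')+p^\rho\mathbb Z_p^e$, or $\mathbb Z_p^e$ if $\mathcal M(D')$ is unbounded. Apply Lemma 3.4 along lines parallel to the axes. Let $A_0\ge1$ and $c_0$ be the resulting constants, and put $A=dA_0$.

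Bounded submodules are closed. Hence, for all large $\rho$, an $A$-exceptional cube has two children whose lattices are at distance greater than $A$. It then has two children, differing in one coordinate, whose lattices are at distance greater than $A_0$. There are $dp^{(j+1-i)(d-1)}$ rows of cubes of level $j+1$, and each accounts for at most $c_0$ exceptional cubes. ∎

**Proposition 3.6.** *Let $y_k\colon\mathbb Z_p^d\to\mathbb Q_p^e$ be uniformly definable. There are $A,C\ge1$ and $\alpha>0$ such that almost every $t$ lies in a cube $B$ with the following property for most $k$. The map $y_k$ is continuous on $B$. Moreover, if $F=\max_i|\ell_i\circ y_k|$ for finitely many linear forms $\ell_i$, then $F$ is $(C,\alpha)$-good on $B$ and*

$$\sup\nolimits_DF\le p^A\sup\nolimits_{D'}F\quad\text{for every cube $D\subseteq B$ and every child $D'$.}\tag{3.1}$$

*Proof.* Let $E_{k,N}$ be the union of the set of discontinuities of $y_k$ and all $A$-exceptional cubes of level at least $N$. By Lemmas 3.2 and 3.5, it has volume $O(p^{-N})$. These sets form a definable family. By Lemma 3.1, the cubes of level $N$ that meet $E_{k,N}$ also have total volume $O(p^{-N})$, uniformly in $k$. So almost every $t$ lies in a cube $B$, of some level $N$, which avoids $E_{k,N}$ for most $k$. This gives continuity and (3.1).

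It suffices to prove goodness for one linear form. Let $j$ be maximal with $p^{-Aj}\ge\varepsilon$. By (3.1), the set $\{F<\varepsilon\sup_DF\}$ contains no subcube lying $j$ levels below $D$. It is therefore covered by the subcubes of that level which it cuts. By Lemma 3.1, these have total volume at most $cp^{-j}\operatorname{vol}D\le cp\,\varepsilon^{1/A}\operatorname{vol}D$. ∎

### 3.3. Lattices over the value group

**Lemma 3.7.** *Let $\Lambda_\kappa$ be a definable family of lattices indexed by a subset of $\mathbb Z^r$. There are finitely many bases of $\mathbb Q_p^e$ such that each $\Lambda_\kappa$ is within a uniformly bounded distance of a lattice $\bigoplus_ip^{a_i}\mathbb Z_pv_i$, where $(v_i)$ is one of these bases.*

*Proof.* We use induction on $e$. Fix $v_1\ne0$, and let $a_1(\kappa)$ be minimal with $p^{a_1}v_1\in\Lambda_\kappa$. After a finite definable partition of the index set, a single basis $\bar v_2,\dots,\bar v_e$ works for the images $\bar\Lambda_\kappa$ in $\mathbb Q_p^e/\mathbb Q_pv_1$. Choose lifts $v_i$, and let $a_i(\kappa)$ be minimal with $p^{a_i}\bar v_i\in\bar\Lambda_\kappa$. The set

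$$\{b\in\mathbb Q_p:p^{a_i}(v_i+bv_1)\in\Lambda_\kappa\}$$

is a ball of level $a_1-a_i$. By Theorem 2.1, it is a union of $(\Sigma,m)$-classes, with $\Sigma$ and $m$ independent of $\kappa$. Its parent ball is not contained in a class, so its distance from some $\sigma_i\in\Sigma$ is at most $p^m$ times its radius. Therefore $p^{a_i+m}(v_i+\sigma_iv_1)\in\Lambda_\kappa$. Together with $p^{a_1}v_1$, these vectors span a sublattice of bounded index in $\Lambda_\kappa$. There are only finitely many choices for the $\sigma_i$. ∎

## 4. Limit measures of tame sequences

We follow the usual sequence of nondivergence, unipotent invariance and linearization; see [DM, Sh1, EMS]. Section 3 supplies the analytic input for each step.

Call $(\varphi_k)$ *tight* on $B$ if, for every $\varepsilon>0$, some compact subset of $X$ contains $\varphi_k(t)\Gamma$ for all $t\in B$ outside a set of volume at most $\varepsilon$, for most $k$. The main step is the following.

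**Proposition 4.1.** *Let $M$ be embedded, and let $\varphi_k\colon B_0\to M_S$ be tame and tight on a cube $B_0$. Let $Z$ be the set of $t\in B_0$ such that no embedded $M'\subsetneq M$ confines $(\varphi_k)$, using elements of $\Gamma_M$, on a cube containing $t$. For almost every $t\in Z$, the group $M$ is of class $\mathcal F_p$ and $\mu_t=b\,\mathrm m_M$ for some $b\in M_S$.*

For a normal subgroup $N\subseteq M$ of class $\mathcal F_p$, let $Z_N$ be the set of $t\in Z$ for which $\mu_t$ is $N^+$-invariant. In the next two subsections we fix such an $N\ne M$ and a $\mathbb Q$-representation $\rho\colon M\to\mathrm{SL}_q$ with kernel $N$.

### 4.1. Unipotent invariance

**Lemma 4.2.** *Almost every point of $Z_N$ lies in a cube $B$ carrying a uniformly definable, uniformly bounded sequence $\xi_k\colon B\to\mathfrak{gl}_q(\mathbb Q_p)$, with limit $\xi$, such that the following holds. For almost every $t\in Z_N\cap B$, the matrix $\xi(t)$ is nonzero and is the image of a nilpotent element $\tilde\xi\in\operatorname{Lie}M(\mathbb Q_p)$, and $\mu_t$ is invariant under*

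$$W_t=\exp(\mathbb Q_p\tilde\xi)\,N^+.$$

*Proof.* **Step 1: choice of scale.** Put $\psi_k=\rho\circ\varphi_{k,p}$. Work in a cube, of level $j_0$, on which Proposition 3.6 holds for $\psi_k$. Let $r_k(t)$ be the least $r\ge j_0$ such that $\psi_k(t')\psi_k(t)^{-1}\in\mathrm{SL}_q(\mathbb Z_p)$ for all $t'\in t+p^r\mathbb Z_p^d$. By Lemma 3.2, we may pass to a subcube $B$, meeting $Z$, on which $r_k$ has a constant value $j_k$ for most $k$.

We claim that $j_k\to\infty$. Otherwise there is a cube $B'$ meeting $Z$ on which $\varphi_k(t')\varphi_k(t)^{-1}$ stays in $C\,N(\mathbb Q_p)$, for a compact set $C$. Tightness gives $t_k\in B'$ and $\gamma_k\in\Gamma_M$ with $\varphi_k(t_k)\gamma_k$ bounded. Since $N$ is normal, it then confines $(\varphi_k)$ on $B'$. This contradicts the definition of $Z$.

**Step 2: a one-parameter subgroup.** For $h\in\mathbb Q^d$, put

$$w_k(t,h)=\psi_k(t+p^{j_k}h)\,\psi_k(t)^{-1}.$$

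The entries of $\psi_k(\cdot)\psi_k(t)^{-1}$ are linear forms in $\psi_k(\cdot)$. By (3.1), we get $\|w_k(t,h)\|\le p^{Aa}$ for $h\in p^{-a}\mathbb Z_p^d$ and $a\ge0$. Let $w(t,h)$ be the limit. We have

$$w_k(t,h+h')=w_k(t+p^{j_k}h,h')\,w_k(t,h).$$

By Lemma 3.2(2), it follows that $w(t,\cdot)$ is a homomorphism on $\mathbb Q^d$ for almost every $t$.

By minimality of $r_k(t)$ and the same identity, $w_k(t,h)\notin\mathrm{SL}_q(\mathbb Z_p)$ for some $h\in p^{-1}\{0,\dots,p-1\}^d$. One such $h$ works for most $k$. After shrinking $B$ around a regular point, we may assume that $w(\cdot,h)\ne1$ throughout $B$.

The element $w(t,h)$ is divisible in $\mathrm{SL}_q(\mathbb Q_p)$. The eigenvalues of all elements of this group lie in one finite extension of $\mathbb Q_p$, whose only divisible element is $1$. So $w(t,h)$ is unipotent, and

$$w(t,\tau h)=\exp(\tau\xi(t))\quad(\tau\in\mathbb Q),\qquad \xi(t)=\log w(t,h)\ne0.$$

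Define $\xi_k(t)$ by applying to $w_k(t,h)$ the logarithmic series truncated at degree $q$. Let $\tilde\xi$ be the nilpotent part of any lift of $\xi(t)$, and write $u(\tau)=\exp(\tau\tilde\xi)$.

**Step 3: invariance.** Fix $\tau\in\mathbb Q$. Since $N^+$ is semi-algebraic and cocompact in $N(\mathbb Q_p)$, a semi-algebraic section gives

$$\varphi_k(t+p^{j_k}\tau h)\in\beta_k(t)\,N^+\varphi_k(t),$$

where $\beta_k\colon B\to M(\mathbb Q_p)$ is uniformly definable and uniformly bounded. Its limit $\beta(t)$ lies in $u(\tau)N(\mathbb Q_p)$.

The translations by $p^{j_k}\tau h$ preserve Haar measure on $B$ and tend to the identity. So the left-hand side has limit measures $\mu_t$. By tightness, $\mu_t$ and $\beta(t)\mu_t$ have the same image in $M_S/N^\natural\Gamma_M$ for almost every $t$. For such $t\in Z_N$, Lemma 2.4 gives $\beta(t)\mu_t=\mu_t$.

Thus the stabilizer of $\mu_t$ contains $N^+$ and meets $u(\tau)N(\mathbb Q_p)$ for every $\tau\in\mathbb Q$. The compact $p$-adic Lie group $Q=N(\mathbb Q_p)/N^+$ has a basis of open characteristic subgroups. Hence the divisible group $u(\mathbb Q_p)$ acts trivially on $Q$ by conjugation. Choose $u(\tau/i!)n_i$ in the stabilizer, with $n_i\in N(\mathbb Q_p)$. Its $i!$-th power lies in $u(\tau)n_i^{i!}N^+$, and $n_i^{i!}\to1$ in $Q$ as $i\to\infty$. The stabilizer is closed, so it contains $u(\tau)$, and therefore $W_t$. ∎

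### 4.2. Linearization

Keep this notation. For $g\in M_S$, let $L(t,g)$ be the smallest $\mathbb Q$-subgroup containing $g_p^{-1}W_tg_p$. It is of class $\mathcal F_p$ and strictly contains $N$. Equivalently, it is the smallest $\mathbb Q$-subgroup $L\supseteq N$ with $\operatorname{Ad}\rho(g_p)^{-1}\xi(t)\in\operatorname{Lie}\rho(L)$. Replacing $g$ by $g\gamma$ conjugates it by $\gamma$.

**Lemma 4.3.** *For $\nu$-almost every $(t,g\Gamma)$ with $t\in Z_N\cap B$, the group $L(t,g)$ is normal in $M$.*

*Proof.* Suppose not. There are countably many $\mathbb Q$-subgroups, so some non-normal $L$ occurs with positive measure. Put $i=\dim\rho(L)$, and let $M$ act on $V=\bigwedge^i\mathfrak{gl}_q$ through $\operatorname{Ad}\circ\rho$. Let $v_L$ be a rational generator of $\bigwedge^i\operatorname{Lie}\rho(L)$, and put $\Delta=\Gamma_Mv_L$. The identity component $M'$ of the stabilizer of $v_L$ is embedded and different from $M$. We will show that it confines $(\varphi_k)$ near a point of $Z$.

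For $v\in\Delta$, put

$$F_v(t)=\|\varphi_{k,p}(t)v\|_p,\qquad F'_v(t)=\|\xi_k(t)\wedge\varphi_{k,p}(t)v\|_p.$$

After shrinking $B$, Proposition 3.6 shows that, for most $k$, all these functions are continuous, $(C,\alpha)$-good and satisfy (3.1), and that $\varphi_k$ is continuous. Choose a compact set $\mathcal K\subseteq(Z_N\cap B)\times M_S$ with three properties:

- $L(t,g)=L$ on $\mathcal K$;
- its first coordinates are regular for $(\xi_k)$;
- its image in $B\times X$ has $\nu$-measure greater than some $\delta\in(0,1)$.

**Step 1: constants.** Let $\Omega$ be a compact neighborhood of the projection of $\mathcal K$ to $M_S$. Choose $R$ with $R^{-1}\le\|g_wv_L\|_w\le R$ for all $g\in\Omega$ and $w\in S$. Let $\Theta$ be the set of $S$-units $\theta$ with $R^{-2}\le|\theta|_w\le R^2$ for all $w\in S\setminus\{p\}$. It is finite by the product formula. Put $\omega=\max_{\theta\in\Theta}|\theta|_p$, and choose $R'$ with

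$$C(2\omega p^AR/R')^\alpha<\delta.$$

Give $V_S$ the maximum norm over places. Only finitely many $v\in\Delta$ satisfy $\|gv\|\le R'$ for some $g\in\Omega$. Suppose that such a vector $v=\gamma v_L$ satisfies $\xi(t)\wedge g_pv=0$ for some $(t,g)\in\mathcal K$. Then $L\subseteq\gamma L\gamma^{-1}$, so these groups are equal and $v$ is proportional to $v_L$. By compactness, there is therefore $\eta'>0$ such that $\|\xi(t)\wedge g_pv\|_p>2\eta'$ on $\mathcal K$ for each of these finitely many $v$ that is not proportional to $v_L$. Choose $\eta>0$ with

$$C(2\omega p^A\eta/\eta')^\alpha<\delta.$$

Finally, choose a product $\Omega'$ of compact sets, with open $p$-component, such that $\Omega\cdot\operatorname{Stab}_{M(\mathbb Q)}(v_L)\subseteq\Omega'M'_S$. The sets

$$Y_k(\gamma)=\{t\in B:\varphi_k(t)\gamma\in\Omega'M'_S\}\qquad(\gamma\in\Gamma_M)$$

belong to one definable family. By Lemma 3.1, we can fix $j$, larger than the level of $B$, such that the cubes of level $j$ cut by any one of them have total volume less than $\delta/|\Theta|$.

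**Step 2: visits to a neighborhood of $\mathcal K$.** Let $\mathcal O\subseteq B\times\Omega$ be a sufficiently small open neighborhood of $\mathcal K$. We require in particular that each of its first coordinates lies in a cube of level $j$ meeting $Z$. Let $T_k$ be the set of $t$ for which $(t,\varphi_k(t)\gamma(t))\in\mathcal O$ for some $\gamma(t)\in\Gamma_M$, and put $v(t)=\gamma(t)v_L$.

For most $k$, we have $\operatorname{vol}T_k>\delta$. By regularity and the choice of $\eta'$, we also have, for most $k$ and all $t\in T_k$:

- (a) $\|\varphi_k(t)v(t)\|\le R$ and $F'_{v(t)}(t)\le\eta$;
- (b) every $v\in\Delta$ with $\|\varphi_k(t)v\|\le R'$ and $F'_v(t)\le\eta'$ is proportional to $v(t)$.

For $t\in T_k$, let $D(t)$ be the largest subcube of $B$ containing $t$ on which $F_{v(t)}\le R'$ and $F'_{v(t)}\le\eta'$. Let $t'\in T_k\cap D(t)$. By (b), $v(t)=\theta v(t')$ for some $\theta\in\mathbb Q^\times$. All vectors $\theta^av_L$ with $a\in\mathbb Z$ lie in $\Delta$, which has bounded denominators outside $S$. Hence $\theta$ is an $S$-unit. The components of $\varphi_k$ away from $p$ are constant, so $\theta\in\Theta$. It follows from (a) that

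$$F_{v(t)}\le\omega R\quad\text{and}\quad F'_{v(t)}\le\omega\eta\qquad\text{on }T_k\cap D(t).$$

If $D(t)\ne B$, then maximality and (3.1) give

$$\sup\nolimits_{D(t)}F_{v(t)}>p^{-A}R'\qquad\text{or}\qquad\sup\nolimits_{D(t)}F'_{v(t)}>p^{-A}\eta'.$$

In both cases, goodness yields $\operatorname{vol}(T_k\cap D(t))<\delta\operatorname{vol}D(t)$. The maximal cubes among the $D(t)$ are disjoint and cover $T_k$. Since $\operatorname{vol}T_k>\delta$, one of them must be $B$.

**Step 3: confinement.** Consequently $v(t)$ takes at most $|\Theta|$ values on $T_k$. If $v(t)=\gamma v_L$, then $t\in Y_k(\gamma)$. So $T_k$ is covered by at most $|\Theta|$ sets $Y_k(\gamma)$. By the choice of $j$, some cube of level $j$ meets $T_k$ and is cut by none of them. It is contained in some $Y_k(\gamma_k)$, and it meets $Z$. The same cube occurs for most $k$. Thus $M'$ confines $(\varphi_k)$ on it, a contradiction. ∎

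### 4.3. The proof of Theorem A

*Proof of Proposition 4.1.* Let $N\ne M$, and take a typical $t\in Z_N$. Let $L_t$ be the smallest normal $\mathbb Q$-subgroup of $M$ containing $W_t$. If $L(t,g)$ is normal, it equals $L_t$. By Lemma 4.3, $L_t$ is therefore of class $\mathcal F_p$ and strictly contains $N$.

Decompose $\mu_t$ into $W_t$-ergodic components and apply Theorem 2.2. After conjugating $P$ by an element of $\Gamma$, almost every component is the invariant measure on an orbit $gP'\Gamma/\Gamma$, with $g\in M_S$ and $L(t,g)=L_t$. Then $L_t\subseteq P$. The group $L_t^+$ is generated by divisible groups, so it lies in $P'$, and it is normalized by $g$. Hence $\mu_t$ is $L_t^+$-invariant, that is, $t\in Z_{L_t}$.

There are only countably many $N$. Starting from the trivial group, we find for almost every $t\in Z$ that $M$ is of class $\mathcal F_p$ and $\mu_t$ is $M^+$-invariant.

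Now write $\varphi_{k,p}(t)\in\beta_k(t)M^+$, with $\beta_k$ uniformly definable and uniformly bounded. The image of $\varphi_k(t)$ in $M_S/M^\natural$ is $\beta_k(t)z_k$, where $z_k$ does not depend on $t$. By tightness, $z_k$ converges. So the image of $\mu_t$ is a point mass for almost every $t$, and Lemma 2.4 gives $\mu_t=b\,\mathrm m_M$. ∎

*Proof of Theorem A.* Apply Proposition 3.6 to the matrix entries of $\varphi_{k,p}$ on the exterior algebra, and work in one of the resulting cubes. Each function $\operatorname{cont}(\varphi_kw)$ is a constant multiple of $\|\varphi_{k,p}w\|_p$, and so it is good.

If there are nonzero $w_k\in\bigwedge^i\mathbb Z_S^n$ for which its supremum tends to $0$, then $\varphi_k(t)\Gamma$ leaves every compact set, uniformly on the cube. This is alternative (1). Otherwise the sequence is tight, by Theorem 2.3.

In the tight case, choose for each $t$ an embedded group $M$ of least dimension that confines $(\varphi_k)$ on a cube $B\ni t$. There are countably many pairs $(M,B)$, so we may fix one. Using a semi-algebraic section, write

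$$\varphi_k\gamma_k=b_k\varphi'_k\quad\text{on }B,$$

where both factors are tame, $(b_k)$ is uniformly bounded, and $\varphi'_k$ takes values in $M_S$. The sequence $(\varphi'_k)$ is tight. Any group that confines it near $t$ also confines $(\varphi_k)$ near $t$. So all the points $t$ under consideration belong to the set $Z$ of Proposition 4.1. That proposition and the remark after Lemma 3.2 give alternative (2). ∎

## 5. Equidistribution of expanding translates

We first derive a criterion that does not refer to $\Gamma$. Its condition (a) corresponds to analytic stability in [RZ] and to non-contraction in [BSX].

**Proposition 5.1.** *Let $H\subseteq G$ be a $\mathbb Q_p$-subgroup in which $H^+$ is Zariski dense, and let $h_k\colon\mathbb Z_p^d\to H^+$ be uniformly definable. Suppose that, for every cube $B$ and every $\mathbb Q_p$-representation $V$ of $H$:*

- *(a) there is $c>0$ such that, for most $k$, $\sup_B\|h_kv\|\ge c\|v\|$ for all $v\in V$;*
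- *(b) every $v\in V$ for which $\sup_B\|h_kv\|$ is bounded in $k$ is fixed by $H$.*

*Let $x\in X$. Then almost all the limit measures $\mu_t$ of $h_k(t)x$ equal one homogeneous probability measure. It depends only on $H$ and $x$, and its support is $\overline{H^+x}$.*

*Proof.* Write $x=g\Gamma$. Conjugating by $g_p$, we may assume that $x=\Gamma$. Let $M$ be the smallest $\mathbb Q$-subgroup containing $H$. It is of class $\mathcal F_p$, and we apply Theorem A with $M$ in place of $G$.

By (a) and the inequality $\operatorname{cont}(w)\ge1$, alternative (1) is impossible. Let $M'$, $B$ and $\gamma_k$ be given by alternative (2), and write $M'$ as the stabilizer of a rational vector $v$. The sets $h_k(B)\gamma_kv$ are bounded in $V_S$. By (a), so are the vectors $\gamma_kv$. By discreteness, they equal a fixed $v'$ for most $k$. By (b), $H$ fixes $v'$, and therefore so does $M$. Hence $M'=M$.

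Thus $\mu_t=b\,\mathrm m_M$ with $b\in M_S$. This measure is supported on $\overline{H^+x}\subseteq M^\natural\Gamma/\Gamma$. Therefore $\mu_t=\mathrm m_M$, and the last inclusion is an equality. ∎

The next statement is a variant of the linear lemma in [Sh2]. For a cocharacter $\lambda$, write $V^{\le0}(\lambda)$ for the sum of its nonpositive weight spaces. Put $\lambda_0(z)=\operatorname{diag}(z^e,z^{-1},\dots,z^{-1})$.

**Lemma 5.2.** *Let $\xi_0,\dots,\xi_{e+1}\in\mathbb Q_p^e$ be points, any $e+1$ of which are affinely independent. Let $V$ be a representation of $\mathrm{SL}_{e+1}$. If $u(\xi_i)v\in V^{\le0}(\lambda_0)$ for all $i$, then $v$ is invariant.*

*Proof.* The space $V^{\le0}(\lambda_0)$ is preserved by the stabilizer of the hyperplane $x_0=0$. Let $\Pi_i$ be the hyperplane $x_0+\xi_i\cdot(x_1,\dots,x_e)=0$. The hypothesis thus says that $v\in V^{\le0}(\lambda)$ whenever $\lambda$ has weight $-1$ on some $\Pi_i$ and weight $e$ on any complementary line.

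Choose $e+1$ of these hyperplanes, and let $T$ be the maximal torus preserving them. It contains one such cocharacter for each of them. These cocharacters have sum zero and span the cocharacter space. Hence $T$ fixes $v$.

Choose coordinates in which the hyperplanes are $y_0=0,\dots,y_e=0$ and $\sum_jy_j=0$. The Lie algebra of the stabilizer of $v$ contains the diagonal subalgebra. It also contains, up to scalar matrices, each projection $\sum_jE_{ij}$, which belongs to the torus obtained by omitting $y_i=0$. It therefore contains every $E_{ij}$ with $i\ne j$, and so it equals $\mathfrak{sl}_{e+1}$. ∎

*Proof of Theorem C.* Let $H$ be the image of $\iota$, so that $H^+=\iota(\mathrm{SL}_{e+1}(\mathbb Q_p))$. The maps $h_k=\iota(a_ku(f))$ are uniformly definable, with $p^k$ as a parameter.

Fix a cube $B$. By nondegeneracy, $f(B)$ contains points $\xi_i$ as in Lemma 5.2. Decompose a representation as $V=V^H\oplus V'$, and write $v=v_0+v'$ accordingly. By the lemma, the map sending $v'$ to the positive weight components of the vectors $u(\xi_i)v'$ is injective. Since $a_k=\lambda_0(p^{-k})$, there is $c>0$ with

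$$\sup\nolimits_B\|h_kv\|\ge c\max(\|v_0\|,\,p^k\|v'\|).$$

Both conditions of Proposition 5.1 follow. They hold for every ultrafilter, so the convergence is ordinary convergence. ∎

## 6. Closures of orbits of definable sets

From now on we assume definable Skolem functions. When they are applied, integer parameters are represented by field elements with those valuations.

### 6.1. Decomposition into boxes

**Lemma 6.1.** *Let $Y_{s,\kappa}\subseteq\mathbb Q_p^d$ and $y(s,\kappa,x)\subseteq\mathbb Q_p^e$ be definable families, where $\kappa\in\mathbb Z^r$, $x\in\mathbb Q_p^d$, and each $y(s,\kappa,x)$ is bounded. There is a definable family of maps $\Phi_{s,\lambda}\colon\mathbb Z_p^d\to\mathbb Q_p^d$ whose images, called boxes, cover $\mathbb Q_p^d$ for each $s$, and which has the following properties.*

1. *Each box is contained in or disjoint from each $Y_{s,\kappa}$.*
2. *For fixed $s$ and a fixed cube $B$, the sets $\Phi_{s,\lambda}(B)$ form a definable family indexed by a subset of some $\mathbb Z^{r'}$.*
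3. *Let $\mathcal M(W)$ be the span of $\bigcup_{x\in W}y(s,\kappa,x)$. The span of each box is bounded. For every cube $B$ there is $A_B$, independent of $s,\kappa,\lambda$, such that*
$$p^{A_B}\mathcal M(\Phi_{s,\lambda}(\mathbb Z_p^d))\subseteq\mathcal M(\Phi_{s,\lambda}(B)).$$

*Proof.* Let $d=1$, and take $A,c$ from Lemma 3.5. Apply Theorem 2.1 simultaneously to three families:

- the sets $Y_{s,\kappa}$;
- the level sets of the function $x\mapsto\sup\|y(s,\kappa,x)\|$;
- the unions of the $A$-exceptional balls of level $j$, for $j\in\mathbb Z$.

Choose the elements $\sigma_i(s)$ of $\Sigma_s$ definably. Choose $m'$ with $p^{m'}>c$, and take the $(\Sigma_s,m+m')$-classes as boxes. Parametrize them by

$$t\mapsto\sigma_i(s)+\lambda(1+p^{m+m'}t).$$

No ball inside a box is exceptional. Otherwise the surrounding $(\Sigma_s,m)$-class would contain more than $c$ exceptional balls of one level. This proves (3), and (1) is clear. The image of $B$ is determined by $i$, the valuation of $\lambda$, and an angular component of $\lambda$ of order depending on $B$. This proves (2).

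For $d>1$, apply the case $d=1$ to the last variable, treating the remaining variables $x'$ as parameters. The resulting classes have labels $\kappa'$, consisting of $i$, the valuation of $\lambda$ and its angular component of order $m+m'$. We code the labels by tuples of integers. Apply induction in $x'$, with index $(\kappa,\kappa')$, to:

- the set of $x'$ for which $\kappa'$ labels a class;
- the set of $x'$ for which this class lies in the fiber of $Y_{s,\kappa}$;
- the union of the sets $y(s,\kappa,x',x_d)$ over this class, taken to be empty if there is no such class.

Over each resulting box, parametrize each class as above. Properties (1) and (2) are inherited. Applying (3) first in $x'$ and then in $x_d$ gives (3) in dimension $d$. ∎

### 6.2. Sets that are spread in a subgroup

Identify $U$ with its Lie algebra $\mathbb Q_p^d$ through the exponential map. Algebraic subgroups become Lie subalgebras, and they form a definable family. Algebraic homomorphisms $\ell\colon H\to\mathbb Q_p$ become linear forms. Every proper algebraic subgroup of $H$ lies in the kernel of a nonzero such $\ell$.

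A *slab* in $H$ is a set $\{h\in H:|\ell(h)|\le R\}$ with $\ell\ne0$. A subset of $H$ is *spread in $H$* if it is not contained in a finite union of slabs. For the trivial group, this means that it is nonempty.

**Proposition 6.2.** *Let $E_s\subseteq H_s$ be a definable family of subsets of algebraic subgroups of $U$.*

1. *The set of $s$ for which $E_s$ is spread in $H_s$ is definable.*
2. *If $E_s$ is spread in $H_s$, then $\overline{E_sx}=\overline{H_sx}$ for every $X$ and $x$ as in Theorem B.*

*Proof.* Apply Lemma 6.1 to the sets $E_s$, with $y$ the identity map, and drop $s$ from the notation. For a homomorphism $\ell\colon H\to\mathbb Q_p$, let $\|\ell\|$ be its maximum on $H\cap\mathbb Z_p^d$. We show that $E$ is spread if and only if the following definable condition holds.

> $(*)$ For every $T\in\mathbb N$, there is a box $Q\subseteq E$ with $\sup_Q|\ell|\ge p^T\|\ell\|$ for all $\ell$.

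Suppose that $(*)$ fails for $T$. For each box $Q\subseteq E$, the lattice

$$\Lambda_Q=\{\ell:\|\ell\|\le1,\ \sup\nolimits_Q|\ell|\le1\}$$

contains an element of norm $p^{-T}$. By Lemma 6.1(2), these lattices are indexed by tuples of integers. Lemma 3.7 therefore gives finitely many nonzero $\ell_i$ and a constant $T'$ such that each $\Lambda_Q$ contains some $p^{T'}\ell_i$. So $E$ is covered by the slabs $|\ell_i|\le p^{T'}$.

Conversely, suppose that $(*)$ holds. Let $h_k\colon\mathbb Z_p^d\to E$ parametrize a box chosen for $T=k$. By Lemma 6.1(3),

$$\sup\nolimits_B|\ell\circ h_k|\to\infty\quad\text{for every cube $B$ and every }\ell\ne0.\tag{6.1}$$

If finitely many slabs covered $E$, Lemma 3.2(1) would give a cube mapped into one of them for most $k$. This contradicts (6.1), so $E$ is spread. We have proved (1).

For (2), we check the conditions of Proposition 5.1 for $(h_k)$. Orbits of unipotent groups in representations are closed, by the Kostant–Rosenlicht theorem. So the orbit map $H/\operatorname{Stab}(v)\to V$ is a closed embedding on $\mathbb Q_p$-points. If $h_k(B)v$ is bounded, then $h_k(B)$ is bounded modulo $\operatorname{Stab}(v)$. By (6.1), this stabilizer is $H$. This is condition (b).

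For (a), consider the lattices $\Lambda_k=\{v:\sup_B\|h_kv\|\le1\}$. By Lemmas 6.1(2) and 3.7, for most $k$ they are within bounded distance of $\bigoplus_ip^{a_{k,i}}\mathbb Z_pv_i$, for one fixed basis $(v_i)$. Each closed orbit $Hv_i$ is bounded away from $0$, so the $a_{k,i}$ are bounded below. Thus the $\Lambda_k$ are uniformly bounded, which is (a).

The limit measures of $h_k(t)x$ therefore have support $\overline{Hx}$. They are also supported on $\overline{Ex}$, which proves (2). ∎

### 6.3. The proof of Theorem B

We follow the plan of [PS2]: describe the closure by the cosets that $Y$ approaches, and then use countability to retain finitely many groups.

*Proof of Theorem B.* Fix a matrix realization of $U$. For $j\ge1$, let $K_j$ be the group of elements of $U$ with integral entries that are congruent to $1$ modulo $p^j$. For $c\in U$ and an algebraic subgroup $H$, put

$$E_{j,c,H}=\{h\in H:K_jch\cap Y\ne\emptyset\}.$$

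Let $\mathcal A$ be the set of pairs $(c,H)$ such that $E_{j,c,H}$ is spread in $H$ for every $j$. It is definable by Proposition 6.2(1), and its definition involves only $Y$ and $U$.

**Claim 1.** $\overline{Yx}=\bigcup_{(c,H)\in\mathcal A}c\,\overline{Hx}$.

If $(c,H)\in\mathcal A$, then Proposition 6.2(2) gives

$$c\,\overline{Hx}=c\,\overline{E_{j,c,H}\,x}\subseteq K_j\overline{Yx}$$

for every $j$. Hence $c\,\overline{Hx}\subseteq\overline{Yx}$.

Conversely, let $y_k\in Y$ and $y_kx\to z$. Choose $H$ of least dimension such that $y_k=c_kh_k$, with $c_k$ bounded and $h_k\in H$. Put $c=\lim c_k$, so that $z\in c\,\overline{Hx}$. For each $j$, we have $h_k\in E_{j,c,H}$ for most $k$. If this set were covered by finitely many slabs, then $\ell(h_k)$ would be bounded for some $\ell\ne0$. We could then replace $H$ by $\ker\ell$, contrary to minimality. Thus $(c,H)\in\mathcal A$, and the claim follows.

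Let $F$ be a countable elementary substructure of $(\mathbb Q_p,+,\cdot,Y)$ over which $U$ is defined.

**Claim 2.** *If $(c,H)\in\mathcal A$, and $H'$ is the smallest subgroup defined over $F$ that contains $H$, then $(c,H')\in\mathcal A$.*

The coset $K_jc$ is the intersection of $U$ with a congruence coset of a rational matrix. So $E_{j,c,H'}$ is definable over $F$. If it were not spread in $H'$, elementarity would give a finite cover by slabs defined over $F$. The linear forms of these slabs are nonzero on $H$, by minimality of $H'$. Since $E_{j,c,H}\subseteq E_{j,c,H'}$, the set $E_{j,c,H}$ would not be spread in $H$. This proves the claim.

Call $(c,H)\in\mathcal A$ *maximal* if there is no $(c,H')\in\mathcal A$ with $H'\supsetneq H$. The groups occurring in maximal pairs form a definable subset of the union of the Grassmannians of $\operatorname{Lie}U$. By Claim 2, they are all defined over $F$, so this subset is countable. A countable definable set is finite, because its coordinate projections are semi-algebraic. Let $H_1,\dots,H_r$ be these groups, and put

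$$C_i=\{c\in U:(c,H_i)\in\mathcal A\}.$$

Each $C_i$ is definable. It is closed because $E_{j,c,H_i}$ depends only on the coset $K_jc$. Every pair in $\mathcal A$ lies below a maximal pair with the same first coordinate. Claim 1 now gives $\overline{Yx}=\bigcup_iC_i\,\overline{H_ix}$. ∎

## References

- [BSX] M. Bersudsky, N. A. Shah, H. Xing, *Equidistribution of polynomially bounded o-minimal curves in homogeneous spaces*, arXiv:2407.04935.
- [CCL] S. Chambille, P. Cubides Kovacsics, E. Leenknegt, *Exponential-constructible functions in P-minimal structures*, J. Math. Log. 20 (2020).
- [CD] P. Cubides Kovacsics, F. Delon, *Definable completeness of P-minimal fields and applications*, arXiv:2007.07521.
- [CL] P. Cubides Kovacsics, E. Leenknegt, *Integration and cell decomposition in P-minimal structures*, J. Symb. Log. 81 (2016).
- [De] J. Denef, *p-adic semi-algebraic sets and cell decomposition*, J. Reine Angew. Math. 369 (1986).
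- [DG] S. Das, A. Ganguly, *Dirichlet improvability for S-numbers*, arXiv:2201.12162.
- [DH] L. Darnière, I. Halupczok, *Cell decomposition and classification of definable sets in p-optimal fields*, J. Symb. Log. 82 (2017).
- [DHM] L. van den Dries, D. Haskell, D. Macpherson, *One-dimensional p-adic subanalytic sets*, J. London Math. Soc. 59 (1999).
- [DM] S. G. Dani, G. A. Margulis, *Limit distributions of orbits of unipotent flows and values of quadratic forms*, Adv. Soviet Math. 16 (1993).
- [DS] H. Davenport, W. M. Schmidt, *Dirichlet's theorem on Diophantine approximation II*, Acta Arith. 16 (1970).
- [DvdD] J. Denef, L. van den Dries, *p-adic and real subanalytic sets*, Ann. of Math. 128 (1988).
- [EMS] A. Eskin, S. Mozes, N. A. Shah, *Unipotent flows and counting lattice points on homogeneous varieties*, Ann. of Math. 143 (1996).
- [Gu] A. Guilloux, *Polynomial dynamic and lattice orbits in S-arithmetic homogeneous spaces*, arXiv:0902.1959.
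- [HM] D. Haskell, D. Macpherson, *A version of o-minimality for the p-adics*, J. Symb. Log. 62 (1997).
- [KT] D. Kleinbock, G. Tomanov, *Flows on S-arithmetic homogeneous spaces and applications to metric Diophantine approximation*, Comment. Math. Helv. 82 (2007).
- [Ma] G. A. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
- [MT] G. A. Margulis, G. Tomanov, *Invariant measures for actions of unipotent groups over local fields on homogeneous spaces*, Invent. Math. 116 (1994).
- [PS1] Y. Peterzil, S. Starchenko, *Algebraic and o-minimal flows on complex and real tori*, Adv. Math. 333 (2018).
- [PS2] Y. Peterzil, S. Starchenko, *O-minimal flows on nilmanifolds*, Duke Math. J. 170 (2021).
- [Ra] M. Ratner, *Raghunathan's conjectures for Cartesian products of real and p-adic Lie groups*, Duke Math. J. 77 (1995).
- [RZ] R. Richard, T. Zamojski, *Limit distributions of translated pieces of possibly irrational leaves in S-arithmetic homogeneous spaces*, arXiv:1604.08494.
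- [Sh1] N. A. Shah, *Limit distributions of polynomial trajectories on homogeneous spaces*, Duke Math. J. 75 (1994).
- [Sh2] N. A. Shah, *Equidistribution of expanding translates of curves and Dirichlet's theorem on Diophantine approximation*, Invent. Math. 177 (2009).
- [To] G. Tomanov, *Orbits on homogeneous spaces of arithmetic origin and approximations*, Adv. Stud. Pure Math. 26 (2000).
- [UY] E. Ullmo, A. Yafaev, *Algebraic flows on abelian varieties*, J. Reine Angew. Math. 741 (2018).
- [vdD] L. van den Dries, *Algebraic theories with definable Skolem functions*, J. Symb. Log. 49 (1984).
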